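\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\allowdisplaybreaks

\newcommand{\oC}{\mathbb{C}}
\newcommand{\oZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\half}{\tfrac12}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Dfn}[Thm]{Definition}

\begin{document}

\title[Higgs branches and Coxeter groups]{Higgs branches of $\mathcal N=4$ chiral algebras connected with Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
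We prove the Higgs branch conjecture for $\mathcal N=4$ super Yang--Mills theory with an arbitrary simple gauge algebra. More generally, for any finite Coxeter group $\Gamma$ the $\mathcal N=4$ algebra proposed by Bonetti, Meneghelli and Rastelli is shown to be strongly finitely generated, with associated variety $(\h\oplus\h)/\Gamma$ (for $H_3$ and $H_4$, up to normalization).
\end{abstract}

\maketitle

\section{Introduction}
A four-dimensional $\mathcal N=2$ superconformal theory has a chiral algebra $V$~\cite{Beem}. The Higgs branch conjecture of Beem and Rastelli~\cite{BR} identifies the Higgs branch of the theory with the associated variety
\[
X_V=\operatorname{Spec}(R_V)_{\rm red},\qquad R_V=V/C_2(V).
\]
For $\mathcal N=4$ Yang--Mills theory with gauge algebra $\g$, the chiral algebra $\VV(\g)$ is the relative BRST cohomology of the adjoint $\beta\gamma$ system. The predicted variety is
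\[
\cM_\Gamma=(\h\oplus\h)/\Gamma,
\]
where $\Gamma$ is the Weyl group. Bonetti, Meneghelli and Rastelli~\cite{BMR} conjectured that for every finite Coxeter group there is a simple, strongly finitely generated $\mathcal N=4$ subalgebra of a $\beta\gamma bc$ system with associated variety $\cM_\Gamma$. They gave explicit free fields in rank at most three, extending the rank one construction of Adamovi\'c~\cite{Ad}. For symmetric groups, Arakawa, Kuwabara and M\"oller~\cite{AKM} obtained an algebra with this associated variety from the Hilbert scheme, and He~\cite{He} found strong generators of $\VV(\mathfrak{sl}_N)$. Some other families of gauge theories are treated in~\cite{ADS}. In this paper we treat all $\g$ and all Coxeter groups.

We use screening operators, following Feigin and Tipunin~\cite{FT} (see also~\cite{Sug}), and our algebra can also be described in their geometric terms. Long screening operators define an action of a Borel subgroup $\bB\subset\bG$ on a free field algebra $\F$. The sections of $\bG\times_\bB\F$ form a vertex algebra with the hidden symmetry $\bG$. It is also a kernel of short screenings, and it is studied by reduction to rank one. We take for $\F$ the chiral de Rham algebra of $\h/\Gamma$ and put $\bG=SL(2)$ in every rank. In rank one this point of view is close to~\cite{CNS}. Denote the algebra of sections by $\W_\Gamma$.

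\begin{Thm}\label{thm:main}
Let $\Gamma$ be an irreducible finite Coxeter group with degrees $d_1,\dots,d_\ell$. Then $\W=\W_\Gamma$ is a simple conformal extension of the small $\mathcal N=4$ algebra with central charge $-3\sum(2d_i-1)$, contained in $\ell$ copies of the $\beta\gamma bc$ system, and the following hold.
\begin{enumerate}
\item $R_\W$ is a finite module over the subalgebra generated by $2\ell$ elements $\beta_i,\bar\beta_i$ of weights $d_i/2$. In particular, $\W$ is strongly finitely generated.
\item There is a finite bijective Poisson morphism $\cM_\Gamma\to X_\W$, and $X_\W$ has finitely many symplectic leaves.
\item This morphism is an isomorphism if $\Gamma$ is not of type $H_3$ or $H_4$.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{thm:higgs}
For every simple Lie algebra $\g$, the algebra $\VV(\g)$ is strongly finitely generated and $X_{\VV(\g)}\cong\cM_\Gamma$ as Poisson varieties.
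\end{Thm}

For $H_3$ and $H_4$ we obtain only that $\cM_\Gamma$ is the normalization of $X_\W$. We do not know whether $X_\W$ is normal in these two cases.

The description by screenings is local on $\h/\Gamma$, so induction on the rank controls $R_\W$ away from the origin. The difficulty is at the origin, where infinitely many generators or an extra component of $X_\W$ could sit. Using self-duality, we turn them into a sequence of vectors of growing weight on which each field has poles of bounded order. We then lower these orders step by step until we reach a contradiction.

The paper is organized as follows. Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:scr} introduces the screenings and localizes their kernel. In Section~\ref{sec:voa} we identify the kernel with the sections of a bundle on $\oC P^1$ and prove its self-duality. Section~\ref{sec:var} contains the main argument. In Section~\ref{sec:gauge} we pass to gauge theory.

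\section{Preliminaries}\label{sec:prelim}
Let $\Gamma$ be a finite real reflection group, irreducible unless stated otherwise. It acts on the complexified space $\h$ with orthonormal coordinates $x_1,\dots,x_\ell$. Let $\beta_1,\dots,\beta_\ell$ be real homogeneous basic invariants of degrees $d_1\le\dots\le d_\ell$, with $\beta_1=\half\sum x_a^2$. The product $\delta$ of the positive roots is proportional to $\det(\partial_a\beta_i)$. We set $Y=\h/\Gamma$ and $\h^\circ=\{\delta\ne0\}$. All vertex algebras are superalgebras, and $\partial$ without an index is the translation operator.

Let $U$ be a connected smooth affine variety with \'etale coordinates $y_i$, or a formal polydisc. Its chiral de Rham algebra~\cite{MSV} is
\[
\Omega(U)=\cO(U)\otimes\oC[y_{i(-n-1)},\gamma_{i(-n)},b_{i(-n)},c_{i(-n)}]_{n\ge1},
\]
where $b_i,c_i$ are odd, and $\gamma_i(z)y_j(w)$ and $c_i(z)b_j(w)$ have singular part $\delta_{ij}/(z-w)$. A function $f\in\cO(U)$ has the field
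\begin{equation}\label{eq:taylor}
f(z)=\sum_I\frac{\partial^If}{I!}\,\bigl(y(z)-y_{(-1)}\bigr)^I,
\end{equation}
where $\partial^If$ acts by multiplication on the factor $\cO(U)$.

We use the following facts from~\cite[\S\S3--4]{MSV}. The algebra $\Omega(U)$ does not depend on the coordinates, and \'etale maps induce embeddings. The elements $b_i$ and $c_i$ transform as $dy_i$ and $\partial/\partial y_i$. The field $Q=\sum\gamma_ib_i$ changes by $\pm\partial(d\log j)$, where $j$ is the Jacobian. Hence $Q_{(0)}$, which sends $y_i\mapsto b_i$ and $c_i\mapsto\gamma_i$, is canonical. So are two gradings: the \emph{twisted weight} $\tau$, equal to $0$ on $y,c$ and to $1$ on $\gamma,b$, and the \emph{ghost number}, equal to $1$ on $c$ and to $-1$ on $b$.

We put $\F=\Omega(Y)$ and reserve the letters $\gamma_i,b_i,c_i,Q$ for the coordinates $\beta_i$. Then $\F\subset\Omega(\h^\circ)^\Gamma$. For the coordinates $x_a$ we write $p_a,\psi_a,\phi_a$ instead of $\gamma,b,c$, and set $\chi_a=\partial\phi_a$. Thus
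\begin{equation}\label{eq:Q}
Q=\sum_ap_a\psi_a\pm\partial\Bigl(\sum_a(\partial_a\log\delta)\psi_a\Bigr).
\end{equation}
The \emph{charge} $m$ is $1$ on $x$, $-1$ on $p$ and $0$ on $\psi,\phi$. On $\beta_i,\gamma_i,b_i,c_i$ it equals $d_i,-d_i,d_i-1,1-d_i$. The conformal weight is $\Delta=\tau+m/2$, and we put $\bar\tau=\tau+m$.

For $U$ open in $\h$, let $\cL(U)\subset\Omega(U)$ be the subalgebra generated by the functions and by $p,\psi,\chi$. Then
\begin{equation}\label{eq:split}
\Omega(U)=\cL(U)\otimes\Lambda(\phi_{1(-1)},\dots,\phi_{\ell(-1)}).
\end{equation}
Give degree $\nu=0$ to the functions and to $p$, degree $\half$ to $\psi,\chi$, and let $\partial$ add $1$. The normally ordered monomials with $\nu\ge j$ define a decreasing filtration of $\cL(U)$. A term with $k$ Wick contractions in $u_{(n)}v$ has degree $\nu(u)+\nu(v)-n-1+k$. So the associated graded algebra is the vertex Poisson algebra
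\[
\cO(U)[\partial^{n+1}x,\partial^np,\partial^n\psi,\partial^n\chi]_{n\ge0}.
\]
For $U=\h$ we call it $\cP$. A monomial of $\cP$ has $2(\Delta-\nu)$ letters. The leading term of $u$ is its \emph{symbol}, and $\sigma(u)\in\cO(U)[p]$ denotes its component of degree $\nu=0$. For any subalgebra $V\subset\cL(U)$, the map $\sigma$ is a Poisson homomorphism on $R_V$.

\section{Screening operators}\label{sec:scr}
On $\Omega(\h^\circ)$ we consider the long screening and the short screenings
\begin{equation}
e=K_{(0)},\quad K=\half\sum_a\chi_a\phi_a,\qquad\qquad S_a=\psi_{a(0)}=\oint dx_a .
\end{equation}
The derivation $e$ sends $\psi_a$ to $\chi_a$ and kills $x,p,\phi$. The common kernel of the $S_a$ is $\cL(\h^\circ)$.

The current $K$ belongs to $\F$. Indeed, $\phi_a=\sum_i(\partial_a\beta_i)c_i$. Hence the coefficients of $\partial c_i\,c_j$ and $c_ic_j$ in $2K$ are the invariant polynomial $(\nabla\beta_i,\nabla\beta_j)$ and the invariant one-form $\sum_a\partial_a\beta_j\,d(\partial_a\beta_i)$, evaluated on $\partial x$. An invariant polynomial form is a polynomial form on $Y$~\cite{Sol}.

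\begin{Dfn}
$\W=\W_\Gamma=\F\cap\cL(\h^\circ)$ is the common kernel of the $S_a$ in $\F$.
\end{Dfn}

Screenings of this kind were proposed in low rank in~\cite{Ad,BMR}. The definition makes sense for a reducible $\Gamma$, possibly with fixed vectors. It then gives the tensor product of $\cL(\h^\Gamma)$ and the algebras of the irreducible factors. In rank one we use the following result~\cite[\S6]{Ad}: \emph{$\W_{\oZ_2}$ is the simple small $\mathcal N=4$ algebra of central charge $-9$.} In particular, its weight spaces are finite-dimensional.

For $U$ connected, affine and \'etale over $Y$, let $\W(U)\subset\Omega(U)$ be the kernel of the $S_a$. It is computed on any connected \'etale $U'\to U$ on which the coordinates $x_a$ are defined. The choice does not matter, because the $x_a$ are unique up to $\Gamma$.

\begin{Prop}\label{prop:loc}
\begin{enumerate}
\item $\W(U)=\cO(U)\otimes_{\cO(Y)}\W$ and $R_{\W(U)}=\cO(U)\otimes_{\cO(Y)}R_\W$.
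\item Let $\Gamma'$ be the stabilizer of a point of $\h$. Let $U\subset\h/\Gamma'$ be a principal open neighborhood of its image that is \'etale over $Y$. Then $\W_\Gamma(U)=\W_{\Gamma'}(U)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Part (2) is immediate from the definition. By~\eqref{eq:taylor}, the operators $S_a=\oint\sum_i(\partial x_a/\partial\beta_i)(z)b_i(z)\,dz$ are $\cO(U)$-linear. So the first equality in (1) is the flat base change of a kernel.

Put $N=\cO(U)\otimes C_2(\W)$, and let $v\in\W$, $f\in\cO(U)$. The mode $v_{(n)}$ is a differential operator in the variables $\beta_{i(-1)}$. Its commutator with $\beta_{i(-1)}$ is a sum of modes $v'_{(n')}$ with $v'\in\W$ and $n'<n$. By the Leibniz rule, $v_{(n)}\W(U)\subset N$ for $n\le-2$.

By~\eqref{eq:taylor}, every term of $f_{(n)}$, $n\le-2$, and of $f_{(-1)}-f$ contains a factor $\beta_{i(k)}$ with $k\le-2$. So these operators map $\W(U)$ into $N\cap C_2(\W(U))$. This gives $N\subset C_2(\W(U))$ and $f_{(-1)}N\subset N$.

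The operator $f_{(-1)}-f$ lowers the degree in $\gamma$, so the vectors $f_{(-1)}v$ span $\W(U)$. The formula for the modes of a normally ordered product now gives $(f_{(-1)}v)_{(-2)}\W(U)\subset N$. Hence $N=C_2(\W(U))$.
\end{proof}

\section{The vertex operator algebra $\W_\Gamma$}\label{sec:voa}
\subsection{The action of $\bB$ and the bundle on $\bG/\bB$}
The operator $e$ and the ghost number integrate to an action of the upper triangular subgroup $\bB\subset\bG=SL(2)$ on $\F$ and on $\Omega(\h^\circ)$. On $\cL(\h^\circ)$ it extends to the action of $\bG$ that rotates the doublets $(\psi_a,\chi_a)$. We consider the bundle of vertex algebras
\[
\xi=\bG\times_\bB\F\qquad\text{on}\quad\bG/\bB=\oC P^1 .
\]

By~\eqref{eq:Q} we have $Q\in\W$, and the long screening produces a second supercurrent $\tilde Q=eQ\in\W$. Let $\W^0\subset\W$ be the subalgebra generated by $\beta_1,\dots,\beta_\ell,Q,\tilde Q$. It contains
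\begin{equation}\label{eq:n4}
\begin{gathered}
J^+=\beta_1,\qquad\tilde G=Q_{(0)}\beta_1,\qquad G=\tilde Q_{(0)}\beta_1,\\
H=Q_{(1)}G,\qquad J^-=-\half Q_{(1)}\tilde Q,\qquad T=\half\partial H-Q_{(0)}G.
\end{gathered}
\end{equation}
Here $G=\sum x_a\chi_a=\partial(\sum d_i\beta_ic_i)-\sum\partial\beta_i\,c_i$. Wick's theorem in the coordinates $\beta_i$ gives
\[
H=\sum_i\bigl(d_i\beta_i\gamma_i+(d_i-1)b_ic_i\bigr),\qquad
T=\sum_i(\partial\beta_i\,\gamma_i+\partial c_i\,b_i)-\half\partial H .
\]
Thus $H_{(0)}=m$, and $T$ is a conformal vector with $L_0=\Delta$ and central charge $-3\sum(2d_i-1)$.

\begin{Thm}\label{thm:bundle}
Evaluation at the base point identifies $H^0(\xi)$ with $\W$, and $\W=\W^0$. This algebra is simple, has finite-dimensional weight spaces, and carries a nondegenerate invariant bilinear form. The fields $Q,\tilde Q$ and~\eqref{eq:n4} satisfy the small $\mathcal N=4$ relations.
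\end{Thm}

The proof occupies the rest of the section. Its first step is a reduction to rank one.

\begin{Lemma}\label{lem:symb}
The symbols of elements of $\W$ lie in $\cP^\Gamma$. The weight spaces of $\W$ are finite-dimensional, and $\W=\oC\one\oplus\W_1\oplus\W_{3/2}\oplus\cdots$, where $\W_1$ is spanned by $J^\pm,H$. The small $\mathcal N=4$ relations hold.
\end{Lemma}

\begin{proof}
By~\eqref{eq:Q}, the symbols of $J^+,H,J^-,\tilde G,G,Q,\tilde Q,T$ are
\[
\half x\!\cdot\!x,\ \ x\!\cdot\!p,\ \ -\half p\!\cdot\!p,\ \ x\!\cdot\!\psi,\ \ x\!\cdot\!\chi,\ \ p\!\cdot\!\psi,\ \ p\!\cdot\!\chi,\ \ \half(\partial x\!\cdot\!p-x\!\cdot\!\partial p)+\chi\!\cdot\!\psi .
\]
Let $\Gamma=\oZ_2$. The operator $J^-_{(0)}$ preserves the finite-dimensional weight spaces and lowers the charge, so it is locally nilpotent. On symbols it acts by $-\sum_n\partial^np\;\partial/\partial(\partial^nx)$, which raises the order of any pole at $x=0$. So the symbols have no poles.

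For general $\Gamma$, apply Proposition~\ref{prop:loc} at a generic point of a mirror, where $\Gamma'=\oZ_2$. An element $u\in\W$ is moved into $\W_{\Gamma'}$ by a function that does not vanish at that point. This multiplies its symbol by the same function. Hence the symbol of $u$ is regular along every mirror and lies in $\cP^\Gamma$. The statements on weight spaces follow, because $\h$ is irreducible.

The eight symbols above are those of the $\mathcal N=4$ generators of the free algebra $\cL(\h)$. Their Poisson brackets are therefore the $\mathcal N=4$ relations without central terms. Let $u,v$ be two of our eight fields and $n\ge0$. The difference between $u_{(n)}v$ and the expression prescribed by these relations has $\nu\ge\nu(u)+\nu(v)-n+1$. Its symbol thus has no letters, so the difference is a multiple of $\one$. The Jacobi identity expresses these central terms through the central charge.
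\end{proof}

\subsection{Generators}
Let $\hat\Omega$ be the chiral de Rham algebra of the formal disc at a point of $\h^\circ$. The algebra $\W^0$ contains the following fields of twisted weight one:
\[
b_i=\sum_a(\partial_a\beta_i)\psi_a,\qquad\tilde b_i=\tilde Q_{(0)}\beta_i=\sum_a(\partial_a\beta_i)\chi_a,\qquad\eta_i=Q_{(1)}\tilde b_i .
\]
By~\eqref{eq:Q}, $\eta_i$ equals $\sum_a(\partial_a\beta_i)p_a$ plus a combination of the $\partial x_a$ with function coefficients.

\begin{Lemma}\label{lem:low}
\begin{enumerate}
\item If $u\in\hat\Omega$ is killed by all $\tau$-lowering modes of the fields $\beta_i,b_i,\tilde b_i,\eta_i$, then $\tau(u)=0$.
\item Let $M\subset\hat\Omega$ be a nonzero $\W^0$-submodule whose part $M^0$ of twisted weight zero lies in $\oC[\h]^\Gamma$. Then $\one\in M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Since $\beta_{i(n)}u=0$ for $n\ge0$, the vector $u$ involves no $\gamma$. So it commutes with all functions and involves no $p$. Let $y$ be one of $\psi,\chi,p$. Suppose that $n\ge1$ is the largest index with some $y_{a(n)}u\neq0$. The $n$-th mode of $b_i$, $\tilde b_i$ or $\eta_i$, respectively, sends $u$ to $\sum_a(\partial_a\beta_i)\,y_{a(n)}u$. This cannot vanish for all $i$, because the Jacobi matrix is invertible. So $y_{a(n)}u=0$ for all $n\ge1$, and $u$ involves only functions and the $\phi_{a(-1)}$.

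(2) The module $M$ is graded by $\tau=L_0-\half H_{(0)}$. By (1), $M^0\ne0$, and $M^0$ is a homogeneous ideal of $\oC[\h]^\Gamma$. We claim that
\begin{equation}\label{eq:dunkl}
Q_{(2)}\tilde Q_{(0)}f=\delta^{-1}\nabla^2(\delta f),\qquad f\in\oC[\h]^\Gamma .
\end{equation}
Indeed, $\tilde Q_{(0)}f=\sum(\partial_af)\chi_a=\partial(\sum v_ic_i)-\sum A_{ij}\partial\beta_j\,c_i$. Here $v_i$ and $A_{ij}$ are the components, in the coordinates $\beta$, of $\nabla f$ and of the Hessian endomorphism. The double contractions with $Q$ give
\[
2\sum_i\partial v_i/\partial\beta_i-\operatorname{tr}A=2\delta^{-1}\operatorname{div}(\delta\nabla f)-\nabla^2f .
\]
This is~\eqref{eq:dunkl}, since $\nabla^2\delta=0$.

Now we use the positivity argument familiar from Dunkl operators~\cite{Du}. The space $\delta M^0$ is stable under $\nabla^2$ and under multiplication by invariants. Hence it is stable under $g(\nabla)$ for every homogeneous invariant $g$, since this operator is proportional to $(\operatorname{ad}\nabla^2)^{\deg g}g$. Take a homogeneous $0\ne f\in M^0$, and let $f^*$ be its complex conjugate. The anti-invariant $f^*(\nabla)(\delta f)$ has degree $\deg\delta$, so it is a multiple of $\delta$. It is nonzero, because applying $\delta(\nabla)$ to it gives the squared Fischer norm of $\delta f$. Thus $\one\in M^0$.
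\end{proof}

\begin{Lemma}\label{lem:rigid}
Let $\W^0\subset V\subset\hat\Omega$ be a subalgebra. Assume that $V=\oC\one\oplus V_1\oplus V_{3/2}\oplus\cdots$ with finite-dimensional weight spaces, that $L_1V_1=0$, and that the part of $V$ with $\tau=0$ is $\oC[\h]^\Gamma$. Then $V=\W^0$, and $V$ is simple and isomorphic to its contragredient module.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:low}, every nonzero $\W^0$-submodule of $V$ contains $\one$. So $V$ is simple. The projection $\varepsilon:V\to\oC\one$ is a vector of the contragredient module $V^*$ killed by $L_{-1}$. Hence $a\mapsto a_{(-1)}\varepsilon$ is a homomorphism of $\W^0$-modules $\W^0\to V^*$ (\cite{Li}; see~\cite{KMP} for half-integer weights and arbitrary parity). The annihilator of its image is a submodule of $V$ not containing $\one$, so it is zero. Thus the map is onto. Comparing the dimensions of weight spaces gives $\W^0=V\cong V^*$.
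\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
By Lemma~\ref{lem:symb}, we may apply Lemma~\ref{lem:rigid} to $V=\W$. It remains to compute $H^0(\xi)$. By~\eqref{eq:split}, the bundle $\bG\times_\bB\Omega(\h^\circ)$ is a sum of the trivial bundle with fiber $\cL(\h^\circ)$ and of line bundles $\cO(-j)$ with $j>0$. So its space of sections is $\cL(\h^\circ)$, and $H^0(\xi)$ is the largest $\bG$-submodule of $\cL(\h^\circ)$ contained in $\F$. The $\beta_i$ are $\bG$-invariant, and $Q,\tilde Q$ span a doublet by~\eqref{eq:Q}. Therefore $\W^0\subset H^0(\xi)\subset\W=\W^0$.
\end{proof}

We record some consequences. Up to a root of unity, the adjoint of $a_{(n)}$ for the invariant form is
\begin{equation}\label{eq:adj}
\sum_{j\ge0}\frac1{j!}(L_1^ja)_{(2\Delta(a)-j-n-2)} .
\end{equation}
The zero modes of $J^\pm,H$ integrate to a second group $SL(2)$ of automorphisms of $\W$. The map $\sigma:R_\W\to\oC[\h\oplus\h]^\Gamma$ is equivariant for it. The Weyl element $w$ of this group interchanges $\tau$ and $\bar\tau$, and we put $\bar\beta_i=w\beta_i$. Hence $\tau,\bar\tau\ge0$ on $\W$, and the parts with $\tau=0$ and $\bar\tau=0$ are $\oC[\beta]$ and $\oC[\bar\beta]$. Also $L_1\beta_i=L_1\bar\beta_i=0$ and $\sigma(\bar\beta_i)=\pm\beta_i(p)$.

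\section{The associated variety}\label{sec:var}
We write $R=R_\W$ and prove the following statement by induction on the rank.

\begin{Thm}\label{thm:fin}
$R$ is a finite $\oC[\beta,\bar\beta]$-module, and $\ker\sigma$ consists of nilpotent elements.
\end{Thm}

\subsection{Away from the origin}
\begin{Lemma}\label{lem:away}
Let $f$ be one of the $\beta_i$.
\begin{enumerate}
\item There is a finite set $E\subset\W$ of homogeneous elements, consisting of $\beta_1,\dots,\beta_\ell$ and of elements with $\tau>0$, which together with $f^{-1}$ generates $R[f^{-1}]$.
\item The elements of $\ker\sigma$ are nilpotent in $R[f^{-1}]$.
\item If $g\in R$ is homogeneous and $\tau(g)>0$, then $f^lg^k\in\sum_j\bar\beta_jR$ for some $k,l$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The stabilizer $\Gamma'$ of a point with $f\ne0$ has smaller rank. So $\W_{\Gamma'}$ is a tensor product of algebras covered by the induction hypothesis and of $\cL(\h^{\Gamma'})$, whose $C_2$-algebra is $\oC[x,p]\otimes\Lambda(\psi,\chi)$. By Proposition~\ref{prop:loc}, the algebra $\cO(U)\otimes_{\cO(Y)}R$ is a localization of $R_{\W_{\Gamma'}}$, compatibly with $\sigma$. Hence it is finitely generated, and $\ker\sigma$ is nil in it. Finitely many such $U$ cover $\{f\ne0\}\subset Y$, so (1) and (2) follow by faithfully flat descent.

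In (3), $\sigma(g)$ vanishes at $p=0$, which is the zero set of the $\sigma(\bar\beta_j)$. The ring $\oC[\h\oplus\h]^\Gamma$ is finite over $\sigma(R)$. Hence a power of $\sigma(g)$ lies in $\sum_j\sigma(\bar\beta_j)\sigma(R)$. Now apply (2).
\end{proof}

\subsection{Orders of poles}
Fix real numbers $s,t$ with $s+t\ge1$. For homogeneous $a\in\W$ we put
\[
\deg a_{(n)}=n+1-s\bar\tau(a)-t\tau(a).
\]
A mode is \emph{positive} if its degree is positive. For a weak $\W$-module $M$, let $M^{s,t}$ be the space of vectors killed by all positive modes. These spaces are analogues of the spaces of fixed vectors of Moy and Prasad~\cite{MP}, and their elements are irregular vectors as in~\cite{Ga}.

The following rules are immediate.
\begin{enumerate}
\item[(a)] The terms $(a_{(j)}a')_{(n+k-j)}$, $j\ge0$, of $[a_{(n)},a'_{(k)}]$ have degree
\[
\deg a_{(n)}+\deg a'_{(k)}+(j+1)(s+t-1).
\]
\item[(b)] A mode of $a_{(-1)}a'$ is a sum of products of a mode of $a$ and a mode of $a'$, whose degrees add up to its degree.
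\item[(c)] A mode of $\partial a$ of degree $r$ is a multiple of a mode of $a$ of degree $r+s+t-1$.
\end{enumerate}
By (a), modes of degree zero preserve $M^{s,t}$. If $s+t>1$, these rules show that $R$ acts on $M^{s,t}$. An element $a$ acts by its mode of degree zero, or by $0$ if it has no such mode.

\begin{Lemma}\label{lem:test}
Suppose that $f=\beta_i$ has a mode $\theta=f_{(n_0)}$ of degree zero which is injective on $M$. Let $E$ be as in Lemma~\ref{lem:away}. If $v\in M$ is killed by the positive modes of the elements of $E$, then $v\in M^{s,t}$.
\end{Lemma}

\begin{proof}
Call $a$ good if its positive modes kill $v$. We show by induction on $r$ that all elements with $\tau=r$ are good.

Let $\tau(a)+\tau(a')\le r$. Then $\tau(a_{(j)}a')<r$ for $j\ge0$. By (a), modes of $a$ and $a'$ of positive total degree supercommute on $v$. By (b), $a_{(-1)}a'$ is good if $a$ and $a'$ are. By (c), $\partial a$ is good if $a$ is. Hence, in twisted weight $r$, the elements of $C_2(\W)$ and the monomials in $E$ are good. So for any $a$ with $\tau(a)=r$, some $(f_{(-1)})^la$ is good.

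It remains to show that $a$ is good whenever $f_{(-1)}a$ is. Otherwise, let $k$ be maximal with $a_{(k)}v\ne0$, so that $\deg a_{(k)}>0$. Then
\[
0=(f_{(-1)}a)_{(n_0+k+1)}v=\sum_jf_{(j)}a_{(n_0+k-j)}v .
\]
The terms with $j<n_0$ vanish by the choice of $k$. In the terms with $j>n_0$ we may move the positive mode $f_{(j)}$ to the right, so they vanish too. Thus $\theta a_{(k)}v=0$, which contradicts the injectivity of $\theta$.
\end{proof}

\subsection{At the origin}
\begin{proof}[Proof of Theorem~\ref{thm:fin}]
Suppose that the graded subspace
\[
C_2(\W)+\sum_i\beta_{i(-1)}\W+\sum_i\bar\beta_{i(-1)}\W
\]
has infinite codimension. Choose nonzero homogeneous vectors $\lambda_1,\lambda_2,\dots$ orthogonal to it, with weights tending to infinity. By~\eqref{eq:adj},
\begin{equation}\label{eq:lambda}
a_{(n)}\lambda_j=0\quad(n\ge2\Delta(a)),\qquad\beta_{i(n)}\lambda_j=\bar\beta_{i(n)}\lambda_j=0\quad(n\ge d_i-1).
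\end{equation}

Consider the sequences $(v_j)$ in $\W$ with two properties:
\begin{enumerate}
\item[(i)] for every $N$, the vector $v_j$ has no component of weight $\le N$ when $j$ is large;
\item[(ii)] for every $a\in\W$ there are $n_a,j_a$ with $a_{(n)}v_j=0$ for all $n\ge n_a$ and $j\ge j_a$.
\end{enumerate}
Both properties are preserved by the termwise action of modes. By (ii), the sums in the Borcherds identity are uniformly finite. So these sequences, taken modulo eventually zero sequences, form a weak $\W$-module. The mode $\beta_{1(-1)}$ is injective on it, since it is injective on $\F$.

Commutation with a mode of $\beta_i$ lowers the twisted weight of a field, and commutation with a mode of $\bar\beta_i$ lowers $\bar\tau$. Therefore the vectors on which one such mode is nilpotent form a submodule. Let $M$ be the submodule on which all $\bar\beta_{i(n)}$ with $n\ge d_i-1$ are locally nilpotent. For real $s$, let $M_s\subset M$ be the submodule on which all $\beta_{i(n)}$ with $n+1>sd_i$ are locally nilpotent.

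The module $M_s$ depends only on the integers $\lfloor sd_i\rfloor$. It is zero for $s<0$. By~\eqref{eq:lambda}, it contains $(\lambda_j)$ for $s=s_0:=1-1/d_\ell$. From now on, $s\in[0,s_0]$ is the \emph{smallest} number with $M_s\ne0$. Let $\theta_i=\beta_{i(sd_i-1)}$, for those $i$ with $sd_i\in\oZ$. These modes commute and have degree zero for every $t$.

\smallskip
\emph{Step 1: $M^{s,t}\ne0$ for $t=\max(s_0,1-s)$.}
By the minimality of $s$, there is no nonzero vector of $M_s$ on which all the $\theta_i$ are nilpotent. Pass successively to the submodules on which the first, the second, and further $\theta_i$ are locally nilpotent, and stop at the last nonzero one. We obtain a submodule $0\ne M'\subset M_s$ on which some $\theta_i$ is injective. Put $f=\beta_i$ and take $E$ from Lemma~\ref{lem:away}.

The positive modes of $\beta_1,\dots,\beta_\ell$ commute and are locally nilpotent on $M'$. Only finitely many of them act nontrivially on a given vector. So they have a common null vector $v\ne0$ in $M'$. The other elements of $E$ have $\tau>0$, so their positive modes kill $v$ when $t$ is large. By Lemma~\ref{lem:test}, $(M')^{s,t}\ne0$ for large $t$.

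By the same lemma, $(M')^{s,t}$ depends only on the integers $\lfloor s\bar\tau(g)+t\tau(g)\rfloor$, $g\in E$. So there is a smallest $t\ge\max(s_0,1-s)$ with $(M')^{s,t}\ne0$. Suppose that $t>\max(s_0,1-s)$. Then $R$ acts on $(M')^{s,t}$, and $f$ acts injectively. Each $\bar\beta_j$ acts by zero or by the mode with $n+1=td_j>d_j-1$, hence locally nilpotently. By Lemma~\ref{lem:away}(3), every $g\in E$ with $\tau(g)>0$ acts locally nilpotently. These finitely many supercommuting operators have a nonzero common null vector. By Lemma~\ref{lem:test}, it lies in $(M')^{s,t-\epsilon}$ for small $\epsilon>0$. This contradicts the choice of $t$.

\smallskip
\emph{Step 2: $s=0$.}
Suppose that $s>0$, so that $t=\max(s_0,1-s)<1$. Take $0\ne(v_j)\in M^{s,t}$. By (ii), all positive modes of a fixed field kill $v_j$ for large $j$.

We have $\theta_i=\beta_{i(n)}$ with $0\le n\le d_i-2$. Hence both $\theta_i$ and its adjoint, which is a multiple of $\beta_{i(d_i-2-n)}$, lower the twisted weight in $\W$. For each $j$ with $v_j\ne0$, choose a monomial $\Theta_j$ in the $\theta_i$ such that $v_j'=\Theta_jv_j$ is nonzero and is killed by all $\theta_i$. For the other $j$ put $v'_j=0$. The degrees of the $\Theta_j$ may be unbounded, so we have to check (i) and (ii) for $(v'_j)$.

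Fix $N$. The adjoints of all monomials in the $\theta_i$ map $\W_{\le N}$ into one finite-dimensional subspace. It is orthogonal to $v_j$ for large $j$. Then $v_j'$ is orthogonal to $\W_{\le N}$, which gives (i).

Fix a homogeneous $a\in\W$. Let $Z$ be the span of $a$ and of its images under products of the operators $\beta_{i(n)}$, $n\ge0$. This space is finite-dimensional. By (a), the commutator of $\theta_i$ with a positive mode of an element of $Z$ is a sum of such positive modes. For large $j$ all these modes kill $v_j$, and therefore they kill $v_j'$. This gives (ii), and shows that all positive modes kill $(v'_j)$.

Since $t<1$, the modes $\bar\beta_{i(n)}$ with $n\ge d_i-1$ are positive. So $(v'_j)$ is a nonzero vector of $M$. It is killed by all $\beta_{i(n)}$ with $n+1\ge sd_i$. Thus $M_{s-\epsilon}\ne0$ for small $\epsilon>0$, which contradicts the minimality of $s$.

\smallskip
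\emph{Step 3.}
Now $(s,t)=(0,1)$, and the positive modes are exactly the $\tau$-lowering ones. The commuting modes $\bar\beta_{i(d_i-1)}$ have degree zero and are locally nilpotent on $M$. So they kill some $0\ne(v_j)\in M^{0,1}$. For large $j$, Lemma~\ref{lem:low}(1) gives $\tau(v_j)=0$. Such a vector can pair nontrivially only with the part $\bar\tau=0$ of $\W$, which is $\oC[\bar\beta]$. But $v_j$ is orthogonal to all $\bar\beta_{i(-1)}\W$ by~\eqref{eq:adj}. Hence $v_j\in\oC\one$, and $v_j=0$ for large $j$ by (i). This is a contradiction.

\smallskip
So $R/(\beta,\bar\beta)R$ is finite-dimensional, and the graded algebra $R$ is finite over $\oC[\beta,\bar\beta]$. Suppose that a prime ideal of $R$ does not contain $\ker\sigma$. By Lemma~\ref{lem:away}(2), it contains all $\beta_i$. Since $\ker\sigma$ is $w$-stable, it also contains all $\bar\beta_i$. Then it is the ideal of elements of positive weight, which does contain $\ker\sigma$. Hence $\ker\sigma$ lies in every prime ideal.
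\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, (1) and (2)]
The opening assertions and part (1) are Theorems~\ref{thm:bundle} and~\ref{thm:fin}. The latter also gives $R_{\rm red}=\sigma(R)\subset\oC[\cM_\Gamma]$. By $SL(2)$-equivariance, $\sigma(R)$ contains the functions $\beta_i(x+zp)$ for all $z\in\oC$. So $\cM_\Gamma\to X_\W$ is a finite surjective Poisson morphism.

If $(x,p)$ and $(x',p')$ have the same image, then $x'+zp'\in\Gamma(x+zp)$ for all $z$. One element of $\Gamma$ serves for two values of $z$, so the points are $\Gamma$-conjugate. Thus the morphism is bijective.

The space $\cM_\Gamma$ is a finite union of symplectic strata, defined by stabilizers. If $(x,p)$ has stabilizer $\Gamma'$, then so does $x+zp$ for generic $z$, and $d\beta$ at $x+zp$ is injective on $\h^{\Gamma'}$. So the functions $\beta_i(x+zp)$ immerse each stratum, and their Hamiltonian vector fields span its tangent spaces. Hence $X_\W$ has finitely many leaves.
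\end{proof}

\section{Gauge theory}\label{sec:gauge}
Let $\g$ be a simple Lie algebra with Cartan subalgebra $\h$ and Weyl group $\Gamma$. Choose an orthonormal basis of a compact form, containing a basis of $\h$, with structure constants $f_{\kappa\mu\rho}$. In these coordinates we denote the generators of $\Omega(\g)$ by $X,P,b,c$, and the analogues of $Q,\tilde Q,K,e$ by $Q^\g,\tilde Q^\g,K^\g,e^\g$. The Lie--Poisson bivector defines the field $\pi=\half\sum f_{\kappa\mu\rho}X_\kappa c_\mu c_\rho$, and
\[
Q^\g_{(0)}\pi=\sum f_{\kappa\mu\rho}\bigl(X_\kappa P_\mu c_\rho+\half b_\kappa c_\mu c_\rho\bigr)
\]
is the BRST current. So its zero mode $D$ is the chiral Poisson differential of~\cite{Bou,Sop}. The chiral algebra of the gauge theory~\cite{Beem} is the cohomology of the relative complex,
\[
\VV(\g)=H(\cL(\g)^\g,D).
\]

\begin{Thm}\label{thm:gauge}
$\VV(\g)\cong\W_\Gamma$, and $\sigma(R)=\oC[\h\oplus\h]^\Gamma$.
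\end{Thm}

\begin{proof}
The complex $\cL(\g)^\g$ has finite-dimensional weight spaces and a nondegenerate invariant form. The derivation $D$ commutes with the Virasoro algebra, so it is skew-adjoint. Hence $\VV(\g)$ has a nondegenerate invariant form. Its weight zero part is $\oC\one$, so it is simple. Note also that $e^\g$ commutes with $D$, because $\tilde Q^\g_{(0)}\pi=\half\sum f_{\kappa\mu\rho}\partial c_\kappa c_\mu c_\rho$ is a total derivative.

Extend the $\beta_i$ to Casimir functions on $\g$, and pass to the formal neighborhood in $\g$ of a point of $\h^\circ$. By the Darboux theorem with parameters, it has coordinates $(\beta,q_1,\dots,q_{2n})$ such that $\h=\{q=0\}$ and $\pi=\sum_kc^q_kc^q_{n+k}$. The Jacobian of this change of coordinates is constant. Indeed, both volume forms are preserved by Hamiltonian flows, so it suffices to compare them along $\h$. There $d\beta$ is proportional to $\delta\,dx$, and the Liouville form of the orbit is proportional to $\delta^{-1}$ times the Euclidean one. Consequently
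\[
Q^\g=Q+\sum_k\gamma^q_kb^q_k=Q+D\Bigl(\sum_{k\le n}b^q_{n+k}b^q_k\Bigr).
\]

In these coordinates $D$ sends $q\mapsto\pm c^q$ and $b^q\mapsto\pm\gamma^q$, and kills the other generators. It is thus a de Rham differential in the creation operators of type $q$. So its cohomology on the formal neighborhood is the subalgebra $\hat\Omega$ generated by the fields of type $\beta$. The class of a cocycle is found by setting the creation operators of type $q$ to zero. Restriction gives a homomorphism
\[
\Phi:\VV(\g)\to\hat\Omega,
\]
which is injective because $\VV(\g)$ is simple.

The elements $\beta_i$, $Q^\g$ and $\tilde Q^\g=e^\g Q^\g$ are cocycles of the relative complex. We have $\Phi(\beta_i)=\beta_i$ and $\Phi(Q^\g)=Q$. The gradients of the Casimir functions at points of $\h$ lie in $\h$. So setting the fields of type $q$ to zero turns $K^\g$ into $K$. Since $\tilde Q^\g$ is cohomologous to $e^\g Q$, we get $\Phi(\tilde Q^\g)=eQ=\tilde Q$.

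Thus the image of $\Phi$ contains $\W^0$. Formulas~\eqref{eq:n4}, applied in $\cL(\g)$, give its standard conformal vector, so $\Phi$ preserves conformal vectors. The part of the complex with $\tau=0$ is $\oC[\g]^\g=\oC[\h]^\Gamma$, and the part of weight one is spanned by the three currents. Lemma~\ref{lem:rigid} now shows that the image of $\Phi$ is $\W^0=\W$.

For the second statement we use Joseph's theorem~\cite{Jo}: the restriction $\oC[\g\oplus\g]^\g\to\oC[\h\oplus\h]^\Gamma$ is onto. Let $v(X,P)$ be a bihomogeneous invariant, of degree $r$ in $P$. The moment maps $I_\rho=\sum f_{\kappa\mu\rho}X_\kappa P_\mu$ vanish on $\h\oplus\h$. So we may replace $v$ by its projection to the Fischer orthogonal complement of the ideal they generate. (Compare the harmonic representatives in~\cite{BG}.) Then $\sum_{\kappa,\mu}f_{\kappa\mu\rho}\partial_{X_\kappa}\partial_{P_\mu}v=0$ for all $\rho$.

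Put $u=v(X_{(-1)},P_{(-1)})\one$. We have $I_{\rho(0)}u=0$ by invariance, $I_{\rho(1)}u=0$ by the last equation, and $I_{\rho(n)}u=0$ for $n\ge2$. So $u$ is a cocycle.

Apply $\beta_{i_1(0)}\cdots\beta_{i_r(0)}$ to $u$ and to $\Phi(u)$. The results have twisted weight zero. They are the iterated Poisson brackets of $\beta_{i_1},\dots,\beta_{i_r}$ with $v$ and with $\sigma(\Phi(u))$, respectively, and they agree on $\h$. The gradients $\nabla\beta_i$ span $\h$ at each point of $\h^\circ$. Therefore $\sigma(\Phi(u))=v|_{\h\oplus\h}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3) and Theorem~\ref{thm:higgs}]
For Weyl groups, combine Theorems~\ref{thm:fin} and~\ref{thm:gauge}. An irreducible finite Coxeter group that is not a Weyl group is dihedral or of type $H_3$ or $H_4$. For dihedral groups, the polarizations $\beta_i(x+zp)$ generate $\oC[\h\oplus\h]^\Gamma$~\cite{Hu}, so $\sigma$ is onto again.
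\end{proof}

\section{Conclusions}
For $H_3$ and $H_4$, the remaining question is whether every invariant in $\oC[\h\oplus\h]^\Gamma$ is the symbol of a field. Our proof of this uses the Lie algebra $\g$, which is absent in these two cases. The proof of Theorem~\ref{thm:fin} gives no bound on the weights of strong generators. In particular, we do not prove the more precise prediction of~\cite{BMR} that matches multiplets of strong generators with generators of $\oC[\cM_\Gamma]$.

It would be interesting to apply the argument of Section~\ref{sec:var} to other free field realizations attached to Higgs branches~\cite{BeMR}. Its main inputs are self-duality, two commutative subalgebras with locally nilpotent adjoint action, and control of $R$ away from their common zero set.

\end{document}
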